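\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\kk}{\boldsymbol{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
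\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}

\title{Computing Rouquier dimensions of Calabi--Yau hypersurfaces in positive characteristic via singularities of type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

ABSTRACT. Orlov conjectured that the Rouquier dimension of the derived category of a smooth variety equals the dimension of the variety. We prove this for all smooth Calabi--Yau hypersurfaces of dimension $d$ in characteristic $p\geq 2d+2$. In large characteristic we also prove it for smooth anticanonical divisors of Fano manifolds, and for smooth hypersurfaces of general type of degree at most $2d+3$. We show that an arbitrary hypersurface in positive characteristic has Rouquier dimension at most $d+1$.

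\tableofcontents

\section{Introduction}\label{section1}
\subsection{Main results}\label{section:mainresults}
Let $X$ be a projective scheme over a field, and write $D^b(X)$ for its bounded derived category of coherent sheaves. The \emph{Rouquier dimension} $\dim D^b(X)$ is the least number of cones needed to build every object from a single one, when sums, shifts and summands are free of charge. For $X$ smooth of dimension $d$, Rouquier \cite{Rouquier} proved that
\begin{equation*}
    d\leq \dim D^b(X)\leq 2d,
\end{equation*}
and Orlov \cite{OrlovDim} conjectured that the lower bound is always attained. This paper is about the conjecture for divisors, and in particular for those with trivial or ample canonical class. Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$. Our first result is the following.

\begin{theorem}[Theorem \ref{thm:hypersurfaces}]\label{thm1}
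    Let $X\subset \PP^{d+1}_{\kk}$ be a smooth hypersurface of dimension $d\geq 1$ and degree $e$, with $d+2\leq e\leq 2d+3$. If
    \begin{equation*}
        p\,(2d+4-e)\geq 2(d+2)(e-1),
    \end{equation*}
    then $\dim D^b(X)=d$. In particular, Orlov's conjecture holds for every smooth Calabi--Yau hypersurface of dimension $d$ when $p\geq 2d+2$.
\end{theorem}

For example, the conjecture holds for all smooth quartic surfaces when $p\geq 7$, and for all smooth quintic surfaces and quintic threefolds when $p\geq 11$. As far as we are aware, it was not known for a general member of any of these families, in any characteristic.

Theorem \ref{thm1} is a special case of a statement on divisors in globally $F$-regular varieties, a notion we recall in Section \ref{section:background}. The divisor is allowed to be singular.

\begin{theorem}[Theorem \ref{thm:divisors}]\label{thm2}
    Let $Y$ be a normal projective variety of dimension $d+1$ over $\kk$, and let $X$ be an ample effective Cartier divisor contained in the smooth locus of $Y$.
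    \begin{enumerate}[i.]
        \item If $Y$ is globally $F$-regular, then $\dim D^b(X)\leq d+1$.
        \item If the pair $(Y,\frac12X)$ is globally $F$-regular, then $\dim D^b(X)=d$.
    \end{enumerate}
\end{theorem}

Part i.\ applies to every hypersurface in $\PP^{d+1}_{\kk}$, with no condition on the degree or on $p$. Thus the Rouquier dimension of a smooth hypersurface is either $d$ or $d+1$. Part ii.\ has the following consequence.

\begin{corollary}[Corollary \ref{cor:reduction}]\label{cor1}
    Let $Y$ be a complex Fano manifold and $X$ a smooth anticanonical divisor. Then almost all reductions of $X$ to positive characteristic satisfy Orlov's conjecture. The same holds for any smooth ample divisor $X$ such that $-2K_Y-X$ is ample.
\end{corollary}

We do not prove Orlov's conjecture in full, and we prove nothing about it over $\C$; see Section \ref{section:future}.

Our strategy has a parallel in work of Di Dedda \cite{DiDedda} on Fukaya--Seidel categories. There, a singularity on $\mathrm{Sym}^2(\C)$ is analysed on a branched cover, where it becomes a sum of singularities of type A. Its category is then described by generators made of arcs in a disk with stops. The set of all arcs is finite, and it indexes the vertices of an Auslander algebra of type A. Our argument for coherent sheaves can also be described by a cover and arcs.

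The cover we use is a power of the Frobenius morphism. On it, the equation of $X$ becomes a $q$-th power $y_0^q$, where $y_0$ can be taken as a coordinate of a finite projection. This relates $X$ to a thickened hyperplane, whose singularity is of type $A_{q-1}$. As a generator we take the sum of all arcs in a disk with $q$ stops. Since every object of type A splits into arcs, the direction $y_0$ costs no cones, and the remaining coordinates cost $d+1$. This gives part i.\ of Theorem \ref{thm2}. To save the last cone, we use the fact that the morphism given by half a turn of the disk vanishes on every arc. This half turn is the origin of the coefficient $\frac12$ in part ii. The arcs appear only as explicit graded modules, and no symplectic geometry is needed in the proofs.

\subsection{Background}\label{section:background}
\subsubsection{Rouquier dimension}
Let $G$ be an object of a triangulated category $\T$. Denote by $\langle G\rangle_1$ the full subcategory of direct summands of finite sums of shifts of $G$. Inductively, $\langle G\rangle_{n+1}$ consists of the direct summands of objects $E$ that fit in an exact triangle
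\begin{equation*}
    E'\to E\to E''\to E'[1],\qquad E'\in\langle G\rangle_n,\quad E''\in\langle G\rangle_1.
\end{equation*}
The dimension of $\T$ is the least $n$ such that $\T=\langle G\rangle_{n+1}$ for some $G$. An exact functor $\Phi$ sends $\langle G\rangle_n$ into $\langle \Phi G\rangle_n$; it need not be linear over the base field. We will use the following lower bound.

\begin{theorem}[\cite{Rouquier}, Theorem 7.17]\label{thm:lower}
    If $X$ is a reduced separated scheme of finite type over a field, then $\dim D^b(X)\geq \dim X$.
\end{theorem}

Orlov's conjecture is known for affine varieties, quadrics and Grassmannians \cite{Rouquier}, and for curves \cite{OrlovDim}. It is also known for del Pezzo surfaces and some Fano threefolds \cite{BF}, quasi-affine varieties \cite{Olander}, certain blow-ups \cite{Pirozhkov}, and toric varieties \cite{FH,HHL}. Bai and C\^ot\'e \cite{BC} obtained further cases through wrapped Fukaya categories.

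The work closest to ours is that of Ballard, Favero and Katzarkov \cite{BFK}. They proved the conjecture for certain weighted Fermat hypersurfaces and products, some of which are Calabi--Yau, by writing the associated singularity as a sum of ADE singularities. The observation that one Dynkin factor costs no cones is theirs, as is the use of Orlov's comparison \cite{OrlovSg} between sheaves and singularity categories for this problem. In our argument the Dynkin factor is produced by the cover, so the equation of $X$ need not have any special form.

Two other ingredients come from commutative algebra. Frobenius pushforwards were shown to generate derived categories in \cite{BILMP}. The Noether different goes back to \cite{AG} in its homological form, and was applied to strong generation by Iyengar and Takahashi \cite{IT}.

\subsubsection{Global $F$-regularity}
Let $Y$ be a normal projective variety over $\kk$. For a power $q>1$ of $p$, let $F_q\colon Y\to Y$ be the morphism that raises functions to the $q$-th power. We say that an effective divisor $D$ is \emph{$q$-split} if the natural map $\OO_Y\to F_{q*}\OO_Y(D)$ has an $\OO_Y$-linear retraction.

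\begin{definition}[\cite{SS}, Definition 3.1]
    Let $\Delta$ be an effective $\mathbb{Q}$-divisor on $Y$. The pair $(Y,\Delta)$ is \emph{globally $F$-regular} if, for every effective divisor $D$, there is a power $q$ of $p$ such that $\ceil{(q-1)\Delta}+D$ is $q$-split. For $\Delta=0$, we say that $Y$ is globally $F$-regular.
\end{definition}

\begin{remark}\label{rk:split}
    Suppose that $D$ is $q$-split. Then so is any $D'$ with $0\leq D'\leq D$, since the map for $D$ factors through the one for $D'$. In particular, if $(Y,\Delta)$ is globally $F$-regular, then so is $Y$.

    Moreover, all coefficients of $D$ are at most $q-1$. Indeed, suppose that $D\geq qZ$ for a prime divisor $Z$, with equation $z$ at its generic point. There, the image of $1$ lies in $z\cdot F_{q*}\OO_Y(D)$, so no $\OO_Y$-linear map can send it to $1$.
\end{remark}

We quote two results on this notion.

\begin{theorem}[\cite{Smith}, Theorem 3.10]\label{thm:CM}
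    If $Y$ is globally $F$-regular and $L$ is an ample line bundle, then the section ring $\bigoplus_{i\geq0}H^0(Y,L^i)$ is strongly $F$-regular. In particular, it is Cohen--Macaulay.
\end{theorem}

\begin{theorem}[\cite{SS}, Theorem 1.2]\label{thm:SS}
    Let $(Y,\Delta)$ be a projective Kawamata log terminal pair in characteristic zero, with $-(K_Y+\Delta)$ ample. Choose a model of it over a finitely generated $\Z$-algebra $\Lambda$. Then the fibres over the closed points of a dense open subset of $\Spec\Lambda$ are globally $F$-regular.
\end{theorem}

\subsection{Further directions}\label{section:future}
The generator we construct is a pushforward along Frobenius, and there is no reason for it to lift to characteristic zero. For this reason Corollary \ref{cor1} says nothing about the complex variety itself. For smooth hypersurfaces of degree at least $2d+4$, our results do not decide between $d$ and $d+1$. They also do not reach Calabi--Yau varieties that fail to be ample divisors in a globally $F$-regular variety.

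Both parts of Theorem \ref{thm2} are sharp as stated. Let $X$ be a double point in $Y=\PP^1$. Then $(Y,\lambda X)$ is globally $F$-regular for every $\lambda<\frac12$. However, $D^b(\kk[t]/t^2)$ is a Krull--Schmidt category with infinitely many indecomposable objects up to shift, so its dimension is not $0$. Any improvement of the coefficient $\frac12$ must therefore use some regularity of $X$.

\subsection{Structure of the paper}
Section \ref{section:2} studies the thickened hyperplane, first through its singularity category and then through its coherent sheaves. Section \ref{section:3} transports the outcome to a divisor and proves Theorem \ref{thm2}. Theorem \ref{thm1} and Corollary \ref{cor1} are deduced in Section \ref{section:examples}.

\section{The thickened hyperplane}\label{section:2}

\begin{notation}
    For a finitely generated graded $\kk$-algebra $R$ with $R_0=\kk$, let $\gr R$ be the category of finitely generated graded modules, with twists $M(i)_j=M_{i+j}$. Its Serre quotient by the finite-dimensional modules is $\qgr R$. The quotient of $D^b(\gr R)$ by the bounded complexes of free modules is the graded singularity category $\Dsg(R)$. An element $r\in R_i$ defines a natural transformation $r\colon M\to M(i)$ on all of these categories.
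\end{notation}

Fix integers $d\geq0$, $m\geq1$ and $q\geq2$. In this section we work with the rings
\begin{equation*}
    P=\kk[y_0,y_1,\dots,y_{d+1}],\qquad A=P/(y_0^q),
\end{equation*}
where $\deg y_0=1$ and $\deg y_i=m$ for $i\geq1$. We have $A=Q\otimes_{\kk}B$, with $Q=\kk[y_1,\dots,y_{d+1}]$ and $B=\kk[y_0]/(y_0^q)$. The ring $A$ is Gorenstein of dimension $d+1$, and
\begin{equation}\label{eq:gorenstein}
    \RHom_A(\kk,A)\cong\kk(-\alpha)[-d-1],\qquad \alpha:=q-1-(d+1)m.
\end{equation}

\subsection{Arcs and the half turn}\label{section:arcs}
For integers $u<v<u+q$, define the graded $A$-module
\begin{equation*}
    M_{u,v}:=\bigl(A/(y_0^{v-u})\bigr)(-u).
\end{equation*}
The short exact sequence $0\to M_{v,u+q}\to A(-u)\to M_{u,v}\to0$ gives an isomorphism $M_{u,v}\cong M_{v,u+q}[1]$ in $\Dsg(A)$. Up to shift, $M_{u,v}$ therefore depends only on the unordered pair of residues of $u$ and $v$ modulo $q$. It follows that every $M_{u,v}$ is a shift of a summand of
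\begin{equation*}
    G:=\bigoplus_{0\leq u<v\leq q-1}M_{u,v}\in\Dsg(A).
\end{equation*}

\begin{remark}
    Label the boundary segments of a disk with $q$ stops by $\Z/q$, and picture $M_{u,v}$ as the arc joining $u$ to $v$. The $\binom q2$ summands of $G$ are then all the arcs. As in \cite{DiDedda,HKK}, they correspond to the indecomposable modules of the $A_{q-1}$ quiver. The twist $(1)$ rotates the disk by one step, and $y_0$ is the morphism from an arc to its rotation.
\end{remark}

\begin{definition}
    A graded $A$-module is \emph{elementary} if it is isomorphic to $Q\otimes_{\kk}V$ for a finite-dimensional graded $B$-module $V$.
\end{definition}

\begin{lemma}\label{lemma:halfturn}
    Let $C$ be an elementary module, and let $a=\floor{q/2}$. In $\Dsg(A)$, the object $C$ belongs to $\langle G\rangle_1$, and the morphism $y_0^a\colon C\to C(a)$ is zero.
\end{lemma}

\begin{proof}
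    A finite-dimensional graded $B$-module is a direct sum of twists of the modules $B/(y_0^b)$, with $1\leq b\leq q$. We may thus assume that $C$ is a twist of $A/(y_0^b)$. This is free if $b=q$, and it is one of the $M_{u,v}$ otherwise, which proves the first claim.

    If $b\leq a$, then $y_0^a$ acts as zero on $C$. If $b\geq a+1$, then $a+b\geq2a+1\geq q$. In this case $1\mapsto y_0^a$ defines a homomorphism $A/(y_0^b)\to A(a)$, so multiplication by $y_0^a$ factors through a free module.
\end{proof}

\subsection{The singularity category}\label{section:sing}

\begin{lemma}\label{lemma:koszul}
    Every $M\in\gr A$ is a direct summand, in $D^b(\gr A)$, of a complex of elementary modules
    \begin{equation*}
        C_{d+1}\to\dots\to C_1\to C_0,
    \end{equation*}
    with $C_i$ in cohomological degree $-i$.
\end{lemma}

\begin{proof}
    Let $W$ be the span of $y_1,\dots,y_{d+1}$. Tensoring the Koszul resolution of the diagonal $Q$-bimodule with $M$ gives a resolution $K\to M$, with
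    \begin{equation*}
        K_i=Q\otimes_{\kk}\textstyle\bigwedge^iW\otimes_{\kk}M,\qquad 0\leq i\leq d+1.
    \end{equation*}
    Its differential is contraction with the elements $y_\ell\otimes1-1\otimes y_\ell$, for $1\leq\ell\leq d+1$. This is a resolution by graded $A$-modules, where $Q$ acts on the first factor and $B$ on the last.

    The modules $K_i$ need not be finitely generated, so we truncate. For $t\in\Z$, let $M^t\subset M$ be the $B$-submodule generated by the elements of degree at most $t$. It is finite-dimensional, and $W\cdot M^t\subset M^{t+m}$. Hence the elementary modules
    \begin{equation*}
        K_i^t=Q\otimes_{\kk}\textstyle\bigwedge^iW\otimes_{\kk}M^{t-im}
    \end{equation*}
    form a subcomplex $K^t\subset K$. These subcomplexes increase with $t$, and their union is $K$.

    The module $M$ has a resolution by finitely generated free modules, and all the $K^t$ lie in the same bounded range of cohomological degrees. So, in the derived category of all graded $A$-modules,
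    \begin{equation*}
        \Hom(M,K)=\varinjlim_t\Hom(M,K^t).
    \end{equation*}
    The inverse of the quasi-isomorphism $K\to M$ therefore factors through some $K^t$. Thus $M$ is a direct summand of $K^t$.
\end{proof}

\begin{proposition}\label{prop:sing}
    Let $M\in\Dsg(A)$ and $a=\floor{q/2}$. Then $M\in\langle G\rangle_{d+2}$, and the morphism $y_0^a\colon M\to M(a)$ factors through an object of $\langle G\rangle_{d+1}$.
\end{proposition}

\begin{proof}
    Every object of $\Dsg(A)$ is isomorphic to a shift of a module. Both claims pass to shifts and to direct summands, the second because $y_0^a$ is a natural transformation. By Lemma \ref{lemma:koszul}, we may thus replace $M$ with a complex $C=(C_{d+1}\to\dots\to C_0)$ of elementary modules. It has $d+2$ terms, so $C\in\langle G\rangle_{d+2}$ by Lemma \ref{lemma:halfturn}.

    Let $C'$ be the subcomplex $(C_d\to\dots\to C_0)$. We have an exact triangle
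    \begin{equation*}
        C'\to C\xrightarrow{\ \rho\ }C_{d+1}[d+1]\to C'[1].
    \end{equation*}
    By naturality, $\rho(a)\circ y_0^a=y_0^a\circ\rho$. On the right-hand side $y_0^a$ acts on a shift of an elementary module, so this composition vanishes by Lemma \ref{lemma:halfturn}. Hence $y_0^a\colon C\to C(a)$ factors through $C'(a)$. The latter is a complex of $d+1$ elementary modules, so it lies in $\langle G\rangle_{d+1}$.
\end{proof}

\subsection{From the singularity category to sheaves}\label{section:window}
We now transfer Proposition \ref{prop:sing} to $D^b(\qgr A)$. Some care is needed, because the functors relating the two categories do not commute with twists.

For $i\in\Z$, let $\DD_{\geq i}\subset D^b(\gr A)$ be the full subcategory of complexes whose cohomology vanishes in internal degrees less than $i$. The following holds for any connected graded Gorenstein algebra.

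\begin{theorem}[\cite{OrlovSg}, Lemmas 2.3 and 2.4]\label{thm:orlov}
    \leavevmode
    \begin{enumerate}[i.]
        \item Every object of $D^b(\qgr A)$ is isomorphic to the image of some $M\in\DD_{\geq0}$ such that $\Hom(\kk(-j),M[n])=0$ for all $j\geq0$ and $n\in\Z$.
        \item Let $\T_i$ be the full triangulated subcategory of those $M\in\DD_{\geq i}$ such that $\Hom(M,A(-j)[n])=0$ for all $j\geq i$ and $n\in\Z$. Then the quotient functor restricts to an equivalence $\T_i\to\Dsg(A)$.
    \end{enumerate}
\end{theorem}

The next lemma uses the same duality argument as the proof of \cite[Theorem 2.5]{OrlovSg}.

\begin{lemma}\label{lemma:window}
    Let $M$ be as in Theorem \ref{thm:orlov}~i., and let $0\leq a\leq\alpha$. Then $M$ and $M(a)$ both belong to $\T_{-a}$.
\end{lemma}

\begin{proof}
    Both objects lie in $\DD_{\geq-a}$. Since $A$ is Gorenstein, $(-)^\vee=\RHom_A(-,A)$ is a duality on $D^b(\gr A)$. By (\ref{eq:gorenstein}), it sends $\kk(-j)$ to a shift of $\kk(j-\alpha)$, which sits in internal degree $\alpha-j$. The hypothesis on $M$ thus reads
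    \begin{equation*}
        \Hom(M^\vee,\kk(j-\alpha)[n])=0\qquad\text{for all } j\geq0,\ n\in\Z.
    \end{equation*}
    This says that the minimal graded free resolution of $M^\vee$ has no generators of degree at most $\alpha$. Hence $H^n(M^\vee)_\ell=0$ for all $n$ and all $\ell\leq\alpha$.

    Now let $j\geq-a$. We have
    \begin{equation*}
        \Hom(M,A(-j)[n])=H^n(M^\vee)_{-j},\qquad \Hom(M(a),A(-j)[n])=H^n(M^\vee)_{-j-a}.
    \end{equation*}
    Both groups vanish, as $-j-a\leq-j\leq a\leq\alpha$.
\end{proof}

\begin{theorem}\label{thm:hyperplane}
    Let $(a,n)$ be either $(0,d+2)$ or $(\floor{q/2},d+1)$, and assume that $a\leq\alpha$. There exists $H\in D^b(\qgr A)$ such that, for every $N\in D^b(\qgr A)$, the morphism
    \begin{equation*}
        y_0^a\colon N\to N(a)
    \end{equation*}
    factors through an object of $\langle H\rangle_n$.
\end{theorem}

\begin{proof}
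    Let $\tilde G\in\T_{-a}$ correspond to $G$ under the equivalence $\T_{-a}\simeq\Dsg(A)$. Let $H$ be the image of $\tilde G$ in $D^b(\qgr A)$.

    Represent $N$ by an object $M$ as in Theorem \ref{thm:orlov}~i. By Lemma \ref{lemma:window}, $y_0^a\colon M\to M(a)$ is a morphism in $\T_{-a}$. Its image in $\Dsg(A)$ factors through an object of $\langle G\rangle_n$, by Proposition \ref{prop:sing}. Using the equivalence, we conclude that $y_0^a\colon M\to M(a)$ itself factors through an object of $\langle\tilde G\rangle_n\subset\T_{-a}$. It remains to apply the quotient functor $D^b(\gr A)\to D^b(\qgr A)$, which does commute with twists and with multiplication by $y_0$.
\end{proof}

\section{The equality $\dim D^b(X)=\dim X$}\label{section:3}

Until the end of Section \ref{section:proof}, $Y$ is a globally $F$-regular projective variety of dimension $d+1$ over $\kk$. We fix an ample effective Cartier divisor $X$ in the smooth locus of $Y$, and set
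\begin{equation*}
    L=\OO_Y(X),\qquad S=\bigoplus_{i\geq0}H^0(Y,L^i).
\end{equation*}
Let $f\in S_1$ be the equation of $X$. The ring $S$ is a finitely generated domain of dimension $d+2$, and it is Cohen--Macaulay by Theorem \ref{thm:CM}.

Serre's theorem for an ample line bundle (see \cite[Theorem 4.5]{AZ}) identifies $\qgr S$ with $\coh Y$, and the twist $(1)$ with $-\otimes L$. For $q\geq1$, let $X_q\subset Y$ be the subscheme defined by $f^q$. Restricting to the objects killed by $f^q$, we get an identification
\begin{equation*}
    \qgr\bigl(S/(f^q)\bigr)\simeq\coh X_q .
\end{equation*}

\subsection{A separable projection}\label{section:projection}
We first project $Y$ so that the equation of $X$ becomes a coordinate.

\begin{lemma}\label{lemma:normalisation}
    There are $m\geq1$ and $y_1,\dots,y_{d+1}\in S_m$ such that, with $y_0:=f$, the subalgebra $P=\kk[y_0,\dots,y_{d+1}]\subset S$ has the following properties.
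    \begin{enumerate}[i.]
        \item $P$ is a polynomial ring, and $S$ is a free $P$-module of finite rank.
        \item The field extension $\Frac P\subset\Frac S$ is separable.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Choose $m$ such that $L^m$ is very ample, and fix a smooth point $x$ of $Y\setminus X$. The functions $y/f^m$, for $y\in S_m$, embed $Y\setminus X$ in an affine space. Their differentials therefore span the cotangent space at $x$. So, for general $y_1,\dots,y_{d+1}\in S_m$, the functions $u_i=y_i/f^m$ have linearly independent differentials at $x$. As $\dim X=d$, general such $y_i$ also have no common zero on $X$.

    By the second property, $y_0,\dots,y_{d+1}$ have no common zero on $Y$. They are thus a homogeneous system of parameters of $S$, and i.\ follows because $S$ is Cohen--Macaulay. By the first property, $u_1,\dots,u_{d+1}$ is a separating transcendence basis of the function field $\kk(Y)$. Since $\Frac S=\kk(Y)(f)$ and $\Frac P=\kk(u_1,\dots,u_{d+1})(f)$, we obtain ii.
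\end{proof}

We fix such a $P$ from now on. Let $\mu\colon S\otimes_PS\to S$ be the multiplication map.

\begin{lemma}\label{lemma:different}
    There is a homogeneous element $\delta\in S\otimes_PS$, of some degree $j$, such that $J:=\mu(\delta)\in S_j$ is non-zero and
    \begin{equation}\label{eq:central}
        (s\otimes1)\,\delta=(1\otimes s)\,\delta\qquad\text{for all } s\in S.
    \end{equation}
\end{lemma}

\begin{proof}
    Write $K=\Frac P$ and $K'=\Frac S=S\otimes_PK$. As $K'/K$ is finite and separable, there is an element $\varepsilon\in K'\otimes_KK'$ that satisfies (\ref{eq:central}) and has $\mu(\varepsilon)=1$. Since $S$ is free over $P$, the ring $S\otimes_PS$ embeds in its localisation $K'\otimes_KK'$. Choose $c\in P\setminus\{0\}$ with $c\varepsilon\in S\otimes_PS$.

    Each homogeneous component of $c\varepsilon$ satisfies (\ref{eq:central}). As $\mu(c\varepsilon)=c\neq0$, at least one of them has non-zero image under $\mu$.
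\end{proof}

The element $J$ belongs to the Noether different of $S$ over $P$. What matters below is that $m$, $j$ and $J$ have been chosen before $q$.

Let $q\geq2$, and put $A=P/(y_0^q)$ as in Section \ref{section:2}. Then $S/(f^q)=S\otimes_PA$ is free of finite rank over $A$. Restriction and extension of scalars are therefore exact, and they preserve finite-dimensional modules. They induce functors
\begin{equation*}
    \phi_*\colon D^b(X_q)\to D^b(\qgr A),\qquad \phi^*\colon D^b(\qgr A)\to D^b(X_q),
\end{equation*}
which commute with twists.

\begin{proposition}\label{prop:thickening}
    Let $(a,n)$ be either $(0,d+2)$ or $(\floor{q/2},d+1)$, and assume that $a\leq q-1-(d+1)m$. There exists $H'\in D^b(X_q)$ such that, for every $N\in D^b(X_q)$, the morphism
    \begin{equation*}
        f^aJ\colon N\to N(j+a)
    \end{equation*}
    factors through an object of $\langle H'\rangle_n$.
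\end{proposition}

\begin{proof}
    Write $\delta=\sum_is_i\otimes s_i'$. For a graded $S/(f^q)$-module $N$, we have $\phi^*\phi_*N=S\otimes_PN$, with $S$ acting on the first factor. Consider the maps
    \begin{equation*}
        \delta_N\colon N\to(S\otimes_PN)(j),\quad x\mapsto\sum_is_i\otimes s_i'x,
        \qquad\qquad
        \mu_N\colon S\otimes_PN\to N,\quad s\otimes x\mapsto sx.
    \end{equation*}
    Both are $S$-linear, the first one by (\ref{eq:central}), and their composition is multiplication by $J$. They are natural transformations between exact functors, so they pass to $D^b(X_q)$.

    Since $f=y_0$ lies in $P$, the morphism $f^aJ$ equals the composition
    \begin{equation*}
        N\xrightarrow{\ \delta_N\ }\phi^*\phi_*N(j)\xrightarrow{\ \phi^*(y_0^a)\ }\phi^*\phi_*N(j+a)\xrightarrow{\ \mu_N\ }N(j+a).
    \end{equation*}
    Apply Theorem \ref{thm:hyperplane} to the object $\phi_*N(j)$. It shows that the middle morphism factors through an object of $\langle\phi^*H\rangle_n$, so we can take $H'=\phi^*H$.
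\end{proof}

\subsection{The Frobenius cover}\label{section:proof}
We now choose $q$ so that $D^b(X)$ can be recovered from the morphisms in Proposition \ref{prop:thickening}.

\begin{lemma}\label{lemma:choiceq}
    Let $\lambda\in\{0,\frac12\}$, and suppose that $(Y,\lambda X)$ is globally $F$-regular. There is a power $q$ of $p$ such that $a=\floor{\lambda q}$ satisfies $a\leq q-1-(d+1)m$, and such that the map
    \begin{equation}\label{eq:splitmap}
        \OO_Y\to F_{q*}L^{j+a},\qquad 1\mapsto f^aJ,
    \end{equation}
    has an $\OO_Y$-linear retraction.
\end{lemma}

\begin{proof}
    Put $c=(d+1)m$, and let $\divi(J)$ be the divisor of zeros of $J$. By definition, there is a $q$ for which
    \begin{equation*}
        \ceil{(q-1)\lambda X}+(c+1)X+\divi(J)
    \end{equation*}
    is $q$-split. As $(q-1)\lambda+1\geq a$, Remark \ref{rk:split} shows that $(a+c)X+\divi(J)$ is $q$-split. By the same remark, $a+c\leq q-1$, and $aX+\divi(J)$ is $q$-split. The last statement is the required splitting of (\ref{eq:splitmap}).
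\end{proof}

\begin{theorem}\label{thm:divisors}
    We have $\dim D^b(X)\leq d+1$. If $(Y,\frac12X)$ is globally $F$-regular, then $X$ is reduced and $\dim D^b(X)=d$.
\end{theorem}

\begin{proof}
    Take $(\lambda,n)=(0,d+2)$ for the first statement, and $(\lambda,n)=(\frac12,d+1)$ for the second. Let $q$ and $a$ be as in Lemma \ref{lemma:choiceq}, and let $H'$ be as in Proposition \ref{prop:thickening}.

    The scheme-theoretic preimage of $X$ under $F_q$ is $X_q$. Let $\pi\colon X_q\to X$ be the induced morphism. It is finite, since $\kk$ is perfect, and it is flat, since $Y$ is smooth along $X$. So $\pi^*$ and $\pi_*$ are exact functors on coherent sheaves.

    Restricting (\ref{eq:splitmap}) to $X$ gives a split injection of vector bundles $\OO_X\to\pi_*(L^{j+a}|_{X_q})$. Tensor it with an arbitrary object $E\in D^b(X)$. By the projection formula, the result is the composition
    \begin{equation}\label{eq:retract}
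        E\longrightarrow\pi_*\pi^*E\xrightarrow{\ \pi_*(f^aJ)\ }\pi_*\bigl((\pi^*E)(j+a)\bigr),
    \end{equation}
    which is therefore a split monomorphism.

    By Proposition \ref{prop:thickening}, applied to $N=\pi^*E$, the second morphism in (\ref{eq:retract}) factors through an object of $\langle\pi_*H'\rangle_n$. Hence so does the identity of $E$, and $E$ is a direct summand of that object. As $H'$ does not depend on $E$, we have shown that
    \begin{equation*}
        D^b(X)=\langle\pi_*H'\rangle_n .
    \end{equation*}
    This gives both upper bounds.

    It remains to prove the lower bound when $(Y,\frac12X)$ is globally $F$-regular. Suppose that $X\geq2Z$ for a prime divisor $Z$. Then $\ceil{(q'-1)\frac12X}+Z\geq q'Z$ for every power $q'$ of $p$. By Remark \ref{rk:split} this divisor is never $q'$-split, which is a contradiction. So $X$ is a divisor without multiple components in a smooth variety, and it is reduced. Theorem \ref{thm:lower} now gives $\dim D^b(X)\geq d$.
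\end{proof}

\subsection{Hypersurfaces and anticanonical divisors}\label{section:examples}
In this last section we verify the hypothesis of Theorem \ref{thm:divisors} in the cases announced in the introduction.

Let $R=\kk[x_1,\dots,x_r]$ with $r=d+2$, and write $\mm^{[q]}=(x_1^q,\dots,x_r^q)$. Let $g\in R$ be a non-zero form of degree $e\geq1$, defining a hypersurface $X\subset\PP^{d+1}$. Denote by $\nu$ the largest integer such that $g^\nu\notin\mm^{[p]}$, so that $0\leq\nu\leq p-1$. The next two lemmas are standard in the theory of $F$-pure thresholds; the argument for the second is that of Bhatt and Singh \cite{BS}. We include the proofs in order to obtain the explicit bound on $p$.

\begin{lemma}\label{lemma:fedder}
    The variety $\PP^{d+1}$ is globally $F$-regular. If $X$ is reduced and $\nu\geq p/2$, then so is the pair $(\PP^{d+1},\frac12X)$.
\end{lemma}

\begin{proof}
    We first claim that the divisor of a form $h\notin\mm^{[q]}$ is $q$-split. The ring $R$ is free over its subring of $q$-th powers, with basis the monomials whose exponents are all less than $q$. Some basis monomial $x^\beta$ occurs in $h$. Define $\psi\colon R\to R$ by taking the coefficient of $x^\beta$ with respect to this basis and extracting its $q$-th root. Then $\psi(s^qt)=s\psi(t)$ for all $s,t\in R$. Moreover, $\psi$ sends forms of degree $\deg h+qi$ to forms of degree $i$, and $\psi(h)$ is a non-zero constant. After rescaling, $\psi$ thus defines a retraction of the map $\OO\to F_{q*}\OO(\deg h)$ given by $h$. This proves the claim.

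    Let $D$ be an effective divisor with equation $c$, and choose $q$ with $q/p>\deg c$. Then $c\notin\mm^{[q/p]}$. In particular $c\notin\mm^{[q]}$, which proves the first statement.

    As the Frobenius endomorphism of $R$ is flat, we have
    \begin{equation*}
        \bigl(\mm^{[q]}:g^{\nu q/p}\bigr)=\bigl(\mm^{[p]}:g^\nu\bigr)^{[q/p]}\subset\mm^{[q/p]},
    \end{equation*}
    where $I^{[q/p]}$ is the ideal generated by the $(q/p)$-th powers of the elements of $I$. Hence $c\,g^{\nu q/p}\notin\mm^{[q]}$. If $\nu\geq p/2$, it follows that $c\,g^{\floor{q/2}}\notin\mm^{[q]}$. So $\floor{q/2}X+D$ is $q$-split. For reduced $X$, this divisor equals $\ceil{(q-1)\frac12X}+D$.
\end{proof}

\begin{lemma}\label{lemma:nu}
    Suppose that $X$ is smooth, $e\geq2$ and $p\nmid e$. Then either $\nu=p-1$, or $e\nu\geq r(p-e+1)$.
\end{lemma}

\begin{proof}
    By Euler's formula and the smoothness of $X$, the partial derivatives $\partial_ig$ have no common zero other than the origin. They thus form a regular sequence, and the ideal they generate contains every form of degree greater than $r(e-2)$.

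    Assume that $\nu<p-1$. The ideal $\mm^{[p]}$ contains $g^{\nu+1}$ and is stable under each $\partial_i$. As $\nu+1$ is invertible in $\kk$, it contains all the products $g^\nu\partial_ig$. So the non-zero class of $g^\nu$ in $R/\mm^{[p]}$ is killed by every form of degree greater than $r(e-2)$.

    On the other hand, $R/\mm^{[p]}$ is an Artinian Gorenstein algebra with socle in degree $r(p-1)$. Hence some form of degree $r(p-1)-e\nu$ does not kill $g^\nu$. We conclude that $r(p-1)-e\nu\leq r(e-2)$, which is the required inequality.
\end{proof}

\begin{theorem}\label{thm:hypersurfaces}
    Let $X\subset\PP^{d+1}$ be a smooth hypersurface of degree $e$, with $d\geq1$ and $r\leq e<2r$, where $r=d+2$. If $p(2r-e)\geq2r(e-1)$, then $\dim D^b(X)=d$.
\end{theorem}

\begin{proof}
    Since $2r-e\leq r$ and $e\geq3$, the hypothesis gives $p\geq2(e-1)>e$. So Lemma \ref{lemma:nu} applies. The hypothesis can be rewritten as $r(p-e+1)\geq ep/2$, so in both cases of that lemma we have $\nu\geq p/2$. By Lemma \ref{lemma:fedder}, the pair $(\PP^{d+1},\frac12X)$ is globally $F$-regular, and the result follows from Theorem \ref{thm:divisors}.
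\end{proof}

For $e=r$, the condition on the characteristic reads $p\geq2d+2$. This completes the proof of Theorem \ref{thm1}.

\begin{remark}
    For $e=r$, the equality $\nu=p-1$ means that the coefficient of $(x_1\cdots x_r)^{p-1}$ in $g^{p-1}$, which is the Hasse invariant of $X$, is non-zero. Lemma \ref{lemma:fedder} and Theorem \ref{thm:divisors} therefore prove Orlov's conjecture for smooth Calabi--Yau hypersurfaces with non-zero Hasse invariant in every positive characteristic.
\end{remark}

\begin{corollary}\label{cor:reduction}
    Let $Y$ be a smooth complex projective variety, and let $X\subset Y$ be a smooth ample divisor such that $-2K_Y-X$ is ample. Choose a model of $(Y,X)$ over a finitely generated subring $\Lambda\subset\C$. There is a dense open subset $U\subset\Spec\Lambda$ such that the geometric fibre $X_s$ over any closed point $s\in U$ satisfies $\dim D^b(X_s)=\dim X_s$.
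\end{corollary}

\begin{proof}
    The pair $(Y,\frac12X)$ is Kawamata log terminal, and $-(K_Y+\frac12X)$ is ample. By Theorem \ref{thm:SS}, its fibres over the closed points of some dense open subset $U$ are globally $F$-regular.

    This property passes from a finite field to its algebraic closure. Indeed, splittings are preserved by the extension, and any effective divisor on the geometric fibre is bounded above by the sum of its Galois conjugates.

    After shrinking $U$, each geometric fibre $Y_s$ is smooth and connected, and $X_s$ is an ample divisor in it. Theorem \ref{thm:divisors} then applies.
\end{proof}

\end{document}
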